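\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[On the genus of curves with an abelian family]{On the genus of curves with an abelian family,\\ Castelnuovo's theorem for non-linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest genus of a curve carrying a simple $n$-dimensional family of divisors of degree $d$ whose classes fill an abelian variety of dimension $a$, provided that $n\geq 3$, $(n,a)\neq(3,2)$ and $d\geq 30(n+a)^3$. The case $a=0$ is Castelnuovo's theorem. For $a\geq 1$ the extremal curves lie on ruled surfaces over curves of genus $a$. We also show that, on a curve of genus at least $41d^{3/2}$ over a number field, almost every point of degree $d$ is pulled back from another curve or is cut out by a curve on an irregular surface.

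\smallskip
{\em Nous d\'eterminons le genre maximal d'une courbe munie d'une famille ab\'elienne simple de diviseurs de grand degr\'e, et nous d\'ecrivons les points de degr\'e $d$ des courbes de genre au moins $41d^{3/2}$.}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abelian families; the Castelnuovo number}

Throughout, $K$ is a finitely generated subfield of $\C$, and $X$ is a smooth, projective, geometrically connected curve of genus $g$ over $K$. Every complex curve is defined over such a field. We keep track of $K$ for the sake of the arithmetic application. Points and curves are taken over $\C$ unless a field is named.

An {\em abelian family of type $(n,a,d)$} on $X$ is a geometrically irreducible closed $K$-subvariety $F\subset\Sym^dX$, of dimension $n$, whose image $A\subset\Pic^dX$ is a translate of an abelian variety of dimension $a$. For instance, an abelian variety of dimension $a$ in $W^\rho_d(X)$ gives such a family with $n\geq a+\rho$. We call $F$ {\em simple} if it satisfies two conditions.
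\begin{itemize}
\item[(S1)] The generic member of $F$ is not a sum of two non-zero effective divisors rational over $K(F)$.
\item[(S2)] There is no $K$-morphism of degree $\geq2$, from $X$ onto a curve, under which all members of $F$ are pull-backs.
\end{itemize}
Condition (S1) holds in particular when the generic member is reduced and the incidence variety $\{(x,D),\ x\in D\}$ is irreducible over $\C$. Without (S2), the genus is not bounded in terms of $d$.

Write $(m)^+=\max(0,m)$ and put
\begin{equation}\label{pi}
\pi(n,a,d)=a+\sum_{j=1}^{+\infty}\big(d-j(n+a-1)+a-1\big)^+ .
\end{equation}
{\em The number $\pi(n,0,d)$ is Castelnuovo's bound for the genus of a non-degenerate irreducible curve of degree $d$ in $\P^n$.}

\subsection{The problem of the genus}

What replaces Castelnuovo's bound when $a\geq1$, and where do the curves of large genus lie?

The subject begins with Abramovich and Harris \cite{AH}. By Faltings's theorem, infinitely many points of degree $d$ on a curve over a number field give either a map of degree $d$ to $\P^1$ or an abelian family with $a\geq 1$. Abramovich and Harris studied these families by Castelnuovo's method. Their genus bound has a gap in its proof, see \cite{DF} and \cite{KV}. Debarre and Fahlaoui \cite{DF} found curves of genus about $d^2/2$, on the symmetric square of an elliptic curve, which carry unexpected families with $a=1$.

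Kadets and Vogt \cite{KV} treated the least degree $d$ in which there are infinitely many points. If these points are not explained by a covering, they bound $g$ by a quantity asymptotic to $3d^2/4$. They also characterize the curves of Debarre and Fahlaoui by the condition $\dim|2D|=2$. The classification in general is their Main Problem 1.1, and their Question 7.8 asks about a first case with $a=2$.

The known bounds which decrease with $a$ are the following. The inequality $\dim|2D|\geq a$ of \cite{AH} and \cite{KV} leads to a bound asymptotic to $2d^2/(a-1)$. For a family cut out by the translates of a theta divisor, Debarre \cite{D2} obtained the leading term $d^2/(2a-2)$, and Pareschi and Popa \cite{PP} obtained $d^2/(2a)$. Finally, the $d$ points of a member of $F$ define a $d$-web on $F$, and Abel's theorem provides it with $(g-a)$ abelian relations. When this web is in general position, Chern's bound \cite{CG} gives $g-a\leq\pi(n,0,d)$, with leading term $d^2/(2n-2)$.

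\subsection{Statement of the main result}

We shall prove:

\begin{theorem}\label{T1}
Let $n\geq3$, $1\leq a\leq n$, $(n,a)\neq(3,2)$ and $d\geq30(n+a)^3$. If $X$ carries a simple abelian family of type $(n,a,d)$, then
$$g\leq\pi(n,a,d).$$
The bound is attained for every such triple. In case of equality, $X$ is a smooth curve on a $\P^1$-bundle over a curve $C$ of genus $a$, the family is cut out by sections of self-intersection $(n+a-1)$, and $A$ is a translate of the image of the Jacobian of $C$.
\end{theorem}

A more precise statement is Theorem \ref{T3}. When $n=a$, the leading term is $d^2/(4a-2)$, about half of the smallest of those just recalled. To our knowledge, neither the bound nor its leading term was known for any $a\geq3$. The condition on $d$ is what the proof gives, and we do not know the exact bound below it. For all $d$ we have the estimate of Corollary \ref{Cor}.

Our proof shares its broad outline with Tr\'epreau's algebraization of webs of maximal rank \cite{T}. That proof turns on showing that a map of many variables takes its values in a surface, and it does so by a direct calculation at order two. The surface is then identified from the curves it carries. We too look for a surface and then identify it, although no theorem of \cite{T} is used. A calculation at order two produces our surface (Lemma \ref{main}). A second one (Lemma \ref{skew}) constrains its curves. On a rational normal curve we exploit it as in \cite[\S3]{T}, by comparing products of monomials with the same total degree. The other ingredients are classical: Halphen's bound, Clifford's theorem and the classification of surfaces.

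\subsection{Points of degree $d$}

Debarre and Klassen \cite{DK}, and Smith and Vogt \cite{SV}, start from a curve on a given surface and use the surface to control its points of low degree. The next result goes in the opposite direction. We call a closed point a {\em pull-back} if it is the inverse image of a closed point under a $K$-morphism of degree $\geq2$ onto a curve, which may be $\P^1$.

\begin{theorem}\label{T2}
Let $K$ be a number field and $\Sigma$ the set of closed points of degree $d$ of $X$ which are not pull-backs.

1) Suppose $g\geq41d^{3/2}$. There are finitely many irregular surfaces $S_i$ over $K$, with morphisms $\nu_i:X\to S_i$ birational onto their images, and on each $S_i$ an algebraic family of curves $H$ with $0<H^2<d^2/g$, such that all but finitely many points of $\Sigma$ have the form $\nu_i^*H$ with $H$ rational over $K$.

2) For any $g$, suppose that the Zariski closure of $\Sigma$ in $\Pic^dX$ has a component of dimension $a\geq3$. Then $g\leq d^2/(4a-2)+41d^{3/2}$. If moreover $d\geq240a^3$, then $g\leq\pi(a,a,d)$.
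\end{theorem}

Thus the points of degree $d$ have a geometric origin down to a genus of order $d^{3/2}$. The results of \cite{KV} give such an origin for a genus of order $d^2$.

\subsection{What happens if $n\leq 2$ or $(n,a)=(3,2)$}

The existence of the surface, in Theorem \ref{T3}, holds in these cases too. The bound (\ref{pi}) may fail.

Take a general abelian surface with a polarization $H$ of type $(1,2)$, and a general curve $X\in|mH|$, $m\geq3$. The curves algebraically equivalent to $H$ cut out on $X$ a family of type $(3,2,4m)$, which is simple by the argument of \S2.4. Here $g=2m^2+1$, whereas $\pi(3,2,4m)=2m^2-m+2$. A principal polarization gives in the same way counterexamples with $(n,a)=(2,2)$.

\section{Halphen's bound and a more precise version of Theorem \ref{T1}}

\subsection{A projective model}

From now on $F$ is a simple abelian family with $a\geq1$. The word {\em generic} means generic over $K$ and over the data already chosen. By (S1), a generic member $D$ consists of $d$ distinct points, conjugate over $K(D)$. If one of them were algebraic over $K$, so would be $D$. Hence each of them is a generic point of $X$, and $F$ has no base point.

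For $x\in X$, let $Z_x\subset F$ be the hypersurface of members containing $x$. Let $2A$ and $3A$ be the sets of sums of two and three elements of $A$.

\begin{lemma}\label{model}
The map $x\mapsto Z_x$ is injective outside a finite set. Every class in $2A$ or $3A$ is base point free. Every class in $3A$ maps $X$ birationally onto a curve of degree $3d$.
\end{lemma}

\begin{proof}
Outside a finite set, $x\mapsto Z_x$ is a $K$-morphism to a Chow variety of $F$. Let $\phi$ be the induced morphism from $X$ onto the normalization of its image. If a generic $D$ contains $x$, it contains every $y$ with $Z_y=Z_x$. So $D$ is a sum of fibres of $\phi$, and $\deg\phi=1$ by (S2).

Let $x,y\in X$. The classes of the members avoiding $x$ and $y$ cover a dense open set $A'\subset A$. If $M\in2A$, the sets $A'$ and $M-A'$ meet, so $|M|$ has a member avoiding $x$ and $y$. Now let $L\in3A$ and apply this to $M=L-D$. Taking $D$ disjoint from $x$, we see that $|L|$ has no base point. If $Z_x\neq Z_y$, we may take $D$ containing exactly one of the two points, and we see that $|L|$ separates them.
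\end{proof}

The first assertion implies (S2) over any field. Condition (S1) is preserved by the regular extension $K(F)/K$. After this extension if necessary, {\em we assume that $F$ has a $K$-rational point $D_0$.}

\subsection{Results that we quote}

The first is Halphen's bound, proved by Gruson and Peskine \cite{GP}; see also \cite{H} and \cite{CCD}.

\begin{theorem}[Halphen]\label{Halphen}
Let $Y\subset\P^3$ be an integral curve of degree $\delta>\sigma(\sigma-1)$, lying on no surface of degree $<\sigma$. Its genus is at most
$$1+\frac{\delta^2}{2\sigma}+\frac{\delta(\sigma-4)}{2}.$$
\end{theorem}

For curves we also use the theorems of Clifford and Castelnuovo \cite{ACGH}. For surfaces we use the Hodge index theorem and the Enriques--Kodaira classification \cite{BHPV}, together with Debarre's inequality \cite{D1}: {\em a minimal irregular surface of general type satisfies $\omega^2\geq2p_g$, hence $\omega^2\geq2q$.} Here $\omega$ is the canonical class and $q$ the irregularity.

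\subsection{A refinement of Theorem \ref{T1}}

\begin{definition}
The family $F$ is {\em cut out by a surface} if there exist, over $K$, a smooth projective surface $S$, a morphism $\nu:X\to S$ birational onto its image, and an algebraic family of curves $H_D\subset S$ indexed by a dense open subset of $F$, with the following properties: $\nu^*H_D=D$; the generic curve is reduced, and irreducible over $K(F)$; its self-intersection $H^2$ is positive.
\end{definition}

Since $\Pic S\to\Pic X$ maps the classes of the $H_D$ onto a dense subset of $A$, we then have $q(S)\geq a$.

\begin{theorem}\label{T3}
Let $F$ be a simple abelian family of type $(n,a,d)$, with $a\geq1$.

1) Let $k\geq1$ be an integer. If $d\geq81k^2$ and $g>d^2/(2k)+14kd$, then $F$ is cut out by a surface with $H^2<k$.

2) Suppose $n\geq3$ and $(n,a)\neq(3,2)$. If $F$ is cut out by a surface, then $H^2\geq n+a-1$. If equality holds, the surface can be blown down over $\C$ to a $\P^1$-bundle over a curve of genus $a$. The exceptional curves are disjoint from the generic $H_D$, which becomes a section.
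\end{theorem}

\begin{corollary}\label{Cor}
If $g\geq41d^{3/2}$, the family $F$ is cut out by a surface with $H^2<d^2/g$. If $n\geq3$ and $(n,a)\neq(3,2)$, then for every $d$,
$$g\leq\frac{d^2}{2(n+a-1)}+41d^{3/2}.$$
\end{corollary}

The two parts of the theorem are proved in \S3 and \S4, and the corollary in \S5. In the rest of the paper,
$$s:=n+a-1.$$

\subsection{Curves on ruled surfaces}

Let $f:S\to C$ be a $\P^1$-bundle over a curve of genus $a$. Let $R$ be a fibre and $H$ a section with $H^2=s$. Then $\omega_S\equiv-2H+(s+2a-2)R$. An irreducible curve $Y$ with $Y\cdot H=d$ and $Y\cdot R=m\geq1$ has class $mH+(d-ms)R$, and adjunction gives
\begin{equation}\label{adj}
p_a(Y)=a+\sum_{j=1}^{m-1}(d+a-1-js)\leq\pi(n,a,d).
\end{equation}
Equality holds for $m=1+\lfloor(d+a-1)/s\rfloor$.

\begin{proposition}\label{sharp}
For $(n,a,d)$ as in Theorem \ref{T1}, there is a curve of genus $\pi(n,a,d)$ with a simple abelian family of type $(n,a,d)$.
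\end{proposition}

\begin{proof}
Take a curve $C$ of genus $a$ and a line bundle $N$ of degree $s\geq2a-1$ on it. Then $h^0(N)=n$ and $h^1(N)=0$. Let $\xi\in H^1(N^{-1})=H^0(\omega_C\otimes N)^*$ be a sum of evaluations at $a$ general points. These points impose independent conditions on $H^0(N)$ and on $H^0(\omega_C)$. Hence cup product with $\xi$ maps $H^0(N)$ onto $H^1(\OO_C)$.

Let $0\to\OO_C\to E\to N\to0$ be the extension with class $\xi$. Let $S=\P(E)$, and let $H$ be the section given by the quotient $N$. Its normal bundle is $N$, so the Hilbert scheme of $S$ is smooth of dimension $n$ at $H$. Let $\mathcal H$ be a small Zariski neighbourhood of $H$ in it, consisting of sections. The differential of $\mathcal H\to\Pic S$ at $H$ is the above cup product, so $\mathcal H$ dominates a component of $\Pic S$.

As $\xi\neq0$, every quotient bundle of $E$ has slope $\geq1/2$. Choose $m$ giving equality in (\ref{adj}), and a line bundle $B$ on $C$ of degree $d-ms\geq-2s$. Since $m>d/s>8s$, every quotient of $\Sym^mE\otimes B$ has slope $\geq m/2-2s>2a$. The twists of this bundle by $-p-p'$, $p,p'\in C$, therefore have no $H^1$. So $\OO_S(mH)\otimes f^*B$ is very ample. A general member $X$ of its linear system is smooth, of genus $\pi(n,a,d)$.

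Let $F$ be the closure of the family of traces on $X$ of the curves of $\mathcal H$. The map $\Pic^0S\to\Pic^0X$ has finite kernel. Two distinct linearly equivalent sections have distinct traces, because $(H-X)\cdot R<0$. So $F$ has type $(n,a,d)$.

The universal curve over $\mathcal H$ is smooth, irreducible, and dominates $S$. By Bertini's theorem \cite{J}, the inverse image of $X$ in it is smooth and irreducible. This gives (S1).

Let $H'\in\mathcal H$ be general, with normal bundle $N'$. Suppose that (S2) fails. There are then two distinct points $x,y\in X\cap H'$ such that the members of $\mathcal H$ near $H'$ contain $x$ if and only if they contain $y$. Taking tangent spaces, we find that $x$ and $y$ have the same image under the non-constant map defined by $H^0(H',N')$. Such pairs of points of $H'$ form a family of dimension $\leq1$, and each imposes two conditions on $X$. A general $X$ contains none of them.
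\end{proof}

\section{Beginning of the proof: the divisors lie on the curves of a surface}

\subsection{Statement of the main lemma}

Halphen's bound concerns $\P^3$, while our models lie in spaces of uncontrolled dimension. The following lemma passes from one to the other. Analogues of Halphen's theorem in $\P^r$ are known \cite{CCD}, with conditions on the degree which depend on $r$. We need a condition independent of $r$.

\begin{lemma}\label{main}
Let $Y\subset\P^r$, $r\geq3$, be an integral curve of degree $\delta$. Let $\sigma$ be the least degree of a surface containing its general projection to $\P^3$. If $\delta>3\sigma^2$, then $Y$ lies on a unique irreducible surface of degree $\sigma$ in $\P^r$, and this surface is smooth at the generic point of $Y$.
\end{lemma}

\subsection{A calculation}

Write a point of $\C^{r+1}$ as $x=(y,z)$, with $y\in\C^4$ and $z\in\C^{r-3}$. A general projection is given by $w=y+Bz$, where $B=(B_{jl})$ is a matrix. We let $B$ vary in a small ball of general values. The image $Y_B$ of $Y$ has degree $\delta$.

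By minimality, a form of degree $\sigma$ vanishing on $Y_B$ is irreducible. By B\'ezout's theorem it is unique up to a factor. We can therefore choose it, say $P(B,w)$, holomorphic in $B$. After renumbering, $P_0=\partial P/\partial w_0$ is not zero. Having degree $\sigma-1$, it does not vanish on $Y_B$.

Put $\Phi(B,x)=P(B,y+Bz)$, and denote by $\partial_{jl}$ the derivative with respect to $B_{jl}$ {\em at fixed $x$}. In the coordinates $(B,w,z)$,
\begin{equation}\label{der}
\partial_{jl}=\frac{\partial}{\partial B_{jl}}+z_l\frac{\partial}{\partial w_j}.
\end{equation}
The function $\Phi$ vanishes for all $B$ when $x$ lies on the cone over $Y$. So do all its derivatives with respect to the $\partial_{jl}$.

On the open set $\{P_0\neq0\}$, consider the variety $\mathcal V$ with equations
\begin{equation}\label{eqV}
\Phi=0,\qquad \partial_{0l}\Phi=\frac{\partial P}{\partial B_{0l}}+z_lP_0=0,\quad l=1,\ldots,r-3.
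\end{equation}
This is the classical way of recovering a variety from its generic projection. For fixed $B$, the equations have independent differentials. They define a smooth irreducible cone $\mathcal V_B$ of dimension $3$, which is a graph over an open subset of $\{P=0\}$. It contains the generic point of the cone over $Y$. {\em We must show that the map $(B,x)\mapsto[x]$, from $\mathcal V$ to $\P^r$, has rank two.}

Fix $B$, and let $G(w,z)$ be one of the polynomials $\partial_{jl}\Phi$ or $\partial_{jl}\partial_{0l'}\Phi$. It is homogeneous of degree $\sigma$, and by (\ref{der}) it has degree $\leq2$ in $z$. Substitute in $P_0^2G$ the values of the $z_l$ given by (\ref{eqV}). We obtain a form in $w$ of degree $3\sigma-2$, which vanishes on $Y_B$. Since $\delta>\sigma(3\sigma-2)$, this form is divisible by $P$. Hence $G$ vanishes on $\mathcal V_B$.

Thus every vector field $\partial_{jl}$ is tangent to $\mathcal V$. The flows of these fields move $B$ and leave $x$ fixed. So the closure of $\mathcal V_B$ does not depend on $B$. It is the cone over an irreducible surface which contains $Y$ and is smooth at the generic point of $Y$.

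For general $B$, the centre of projection misses this surface, and the projection maps it birationally onto $\{P=0\}$. Its degree is therefore $\sigma$. It is unique because $\delta>\sigma^2$. Lemma \ref{main} is proved.\qed

\subsection{The curves $H_D$}

We prove the first part of Theorem \ref{T3}. Let $L=\OO_X(3D_0)$, and let $Y\subset\P^r$ be the image of $X$ by $|L|$. For generic $D$, Lemma \ref{model} shows that $h^0(L-D)\geq2$ and that the points of $D$ have distinct images. Hence $r\geq3$.

If the general projection of $Y$ to $\P^3$ lay on no surface of degree $<9k$, Theorem \ref{Halphen} would give
$$g\leq1+\frac{d^2}{2k}+\frac{3d(9k-4)}{2}\leq\frac{d^2}{2k}+14kd.$$
So it lies on a surface of least degree $\sigma<9k$, and $3d\geq243k^2>3\sigma^2$. Lemma \ref{main} gives a surface of degree $\sigma$ containing $Y$. It is defined over $K$, by uniqueness. Let $S$ be a resolution of it over $K$, isomorphic to it over the smooth locus. The curve $X$ lifts to a morphism $\nu:X\to S$, birational onto its image. The hyperplane class $\Lambda$ on $S$ is nef, with $\Lambda^2=\sigma$ and $\nu^*\Lambda=L$.

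Let $D$ be generic. The hyperplanes through $D$ define on $S$ a linear system with a fixed part $E$ and a moving part $M$. Their traces on $X$ are the divisors $D+D^*$, with $D^*\in|L-D|$. Since $|L-D|$ has no base point,
\begin{equation}\label{trace}
\nu^*E\leq D.
\end{equation}
Since $M$ and $\Lambda$ are nef, $M^2\leq M\cdot\Lambda\leq\Lambda^2=\sigma<d$. The $d$ points of $\nu(D)$ cannot then all be base points of $M$. So one of them lies on $E$, and by conjugacy all of them do.

Let $H_D$ be the union of the components of $E$ which meet $\nu(D)$. By (\ref{trace}), $\nu^*H_D=D$, and each point of $\nu(D)$ lies on exactly one component. These components are thus conjugate over $K(D)$. Each of them contains a generic point of $\nu(X)$ and differs from $\nu(X)$, so it is not defined over $\overline K$. It therefore moves in an algebraic family, and it is nef. The curve $H_D$ spreads out to a family over a dense open subset of $F$. Let $H$ denote its numerical class.

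Choose $D,D'$ independent and generic, then $D''$ generic among the members of $F$ with class $L-D-D'$. The three divisors are generic and pairwise independent, hence pairwise disjoint. The curves $H_D$, $H_{D'}$, $H_{D''}$ thus have no common component. All three lie in the hyperplane whose trace is $D+D'+D''$. So $\Lambda-3H$ is numerically effective, and
\begin{equation}\label{nine}
9H^2\leq3\Lambda\cdot H\leq\Lambda^2=\sigma<9k.
\end{equation}

It remains to see that $H^2>0$. An irreducible curve of self-intersection $0$ which moves is a fibre of a fibration. So, if $H^2=0$, the components of $H_D$ are fibres of one fibration $f:S\to C$, and $D$ is a sum of fibres of $f\circ\nu$. By Lemma \ref{model}, $f\circ\nu$ has degree one. Then $H_D$ has $d$ components, none of them contracted in $\P^r$. This gives $\Lambda\cdot H\geq d$, contrary to (\ref{nine}).\qed

\section{Small self-intersection: conditions of order one, of order two}

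\subsection{Introduction}

In this section we prove the second part of Theorem \ref{T3}. We assume that $n\geq3$, that $(n,a)\neq(3,2)$, and that $F$ is cut out by a surface $S$ with
$$0<H^2\leq s=n+a-1.$$
We write $H=H_D$, with $D$ generic, and $q=q(S)\geq a$. Two standard consequences of the index theorem will be needed.

\begin{lemma}\label{index}
Let $G\subset S$ be an irreducible curve with $G^2>0$, and $\widetilde G$ its normalization.

1) The map $H^1(\OO_S)\to H^1(\OO_{\widetilde G})$ is injective. In particular, $\widetilde G$ has genus $\geq q$.

2) If $G$ is smooth and \'etale over the base of a fibration $S\to C$ with connected fibres, it is a section.
\end{lemma}

\begin{proof}
If 1) failed, $G$ would be contracted by a non-constant morphism from $S$ to an abelian variety. The pull-back of an ample class would be nef, non-zero and orthogonal to $G$, which is impossible.

For 2), the inverse image of $G$ in the connected \'etale cover $S\times_CG$ is smooth, and each of its components has positive self-intersection. It must therefore be connected. As it contains the diagonal, $G\to C$ has degree one.
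\end{proof}

\subsection{Conditions of the first order}

\begin{lemma}\label{smooth}
The curve $H$ is irreducible over $\C$ and smooth.
\end{lemma}

\begin{proof}
Let $H_1,\ldots,H_c$ be its components. Being conjugate, they have the same self-intersection $s'$, and they are generic members of families of the same dimension $n'$. Since they determine $D$, we have $n\leq cn'$. In particular $n'\geq1$ and $s'\geq0$. Suppose $c\geq2$. We shall show that $H^2\geq2n$, which is absurd since $s<2n$.

Suppose $s'\geq1$. The normalization of $H_1$ has positive genus by Lemma \ref{index}, so $n'\leq h^0(H_1,\OO(H_1))\leq s'$. The index theorem gives $H_i\cdot H_j\geq s'$. Hence $H^2\geq c^2s'\geq2n$.

Suppose $s'=0$. Then $n'=1$, and the $H_i$ are fibres of $p$ distinct fibrations. By conjugacy, each fibration accounts for the same number $b=c/p$ of them. We have $p\geq2$ because $H^2>0$, and $(p,b)\neq(2,1)$ because $c\geq n\geq3$. Hence $H^2\geq p(p-1)b^2\geq2c\geq2n$.

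So $H$ is irreducible. Let $\widetilde H$ be its normalization, $\gamma\geq a$ its genus, and $N$ the pull-back of $\OO_S(H)$ to $\widetilde H$. The map $D\mapsto H_D$ is injective, hence an immersion at the generic point. It identifies $T_DF$ with a subspace
$$V\subset H^0(\widetilde H,N),\qquad\dim V=n,\qquad\deg N=H^2.$$
By the theorems of Riemann--Roch and Clifford, a line bundle on $\widetilde H$ with $n$ independent sections has degree at least $\min(n+\gamma-1,2n-2)\geq s-1$. The base divisor of $V$ thus has degree $\leq1$.

Suppose that $H$ is singular. Let $G(y,t)$ be a local equation of the family, with $t\in F$. Since $D$ is generic, a singular point can be followed as a holomorphic function $y(t)$. Differentiating $G(y(t),t)=0$ gives $\partial_tG(y(t),t)=0$. So all elements of $V$ vanish at the singular point, and their base divisor on $\widetilde H$ has degree $\geq2$. This is a contradiction.
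\end{proof}

\subsection{Conditions of the second order}

The differential of $D\mapsto\OO_S(H_D)$, followed by restriction to $H$, is a linear map
$$e:V\to H^1(\OO_H)=H^0(\omega_H)^*.$$
By Lemma \ref{index}, {\em it has rank $\geq a$.} Put $U=H^0(\omega_H\otimes N^{-1})$ and
$$T(v,v',\eta)=\langle e(v),v'\eta\rangle,\qquad v,v'\in V,\quad\eta\in U.$$
The next lemma expresses a classical obstruction to deforming a divisor; compare \cite{MPP}.

\begin{lemma}\label{skew}
The form $T$ is alternating in $v$ and $v'$.
\end{lemma}

\begin{proof}
Take an arc in $F$ with parameter $t$ and tangent vector $v$. Let $G_i(t)$ be local equations of the corresponding curves, with $G_i(t)=g_{ij}(t)G_j(t)$. On $H$ we can write
$$G_i(t)=tv_i+t^2w_i+O(t^3),\qquad g_{ij}(t)=g_{ij}(0)\big(1+te_{ij}+O(t^2)\big),$$
where $(v_i)$ represents $v$ and $(e_{ij})$ represents $e(v)$. The terms of order two give
$$w_i-g_{ij}(0)w_j=e_{ij}v_i.$$
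So $e(v)\cup v=0$ in $H^1(N)=U^*$, that is, $T(v,v,\eta)=0$.
\end{proof}

\begin{lemma}\label{nonspecial}
We have $U=0$.
\end{lemma}

\begin{proof}
Suppose $u=\dim U\geq1$. By Clifford's theorem, $H^2=2n-2+\varepsilon$ with $\varepsilon\geq0$. The inequality $H^2\leq s$ becomes
\begin{equation}\label{eps}
(n-a)+\varepsilon\leq1.
\end{equation}
Our hypotheses on $(n,a)$ then force $a\geq3$. Clifford's theorem also gives $V=H^0(N)$. By Riemann--Roch and adjunction,
\begin{equation}\label{num}
\gamma=n+u-1+\varepsilon,\qquad\omega_S\cdot H=2u-2+\varepsilon.
\end{equation}

\smallskip
{\em The form $T$ is not zero.} The products $v\eta$ span a space of dimension $\geq n+u-1$, as one sees from their orders of vanishing at a point. The annihilator of $e(V)$ in $H^0(\omega_H)$ has dimension $\leq\gamma-a$, and $\gamma-a\leq u$ by (\ref{eps}) and (\ref{num}). So it cannot contain all the products.

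\smallskip
{\em We have $u\leq1+\varepsilon$.} Consider the map $H\to\P^{n-1}$ defined by $V$.

Suppose first that it is not birational onto its image. Since $n\geq3$ and $H^2\leq2n-1$, it is a double cover of a rational normal curve. So $H$ is hyperelliptic. For a function $\theta$ of degree two on $H$, the complete special series $V$ and $U$ have bases
$$v_0\theta^i\quad(0\leq i\leq n-1),\qquad\eta_0\theta^l\quad(0\leq l\leq u-1).$$
Put $e_i(m)=\langle e(v_0\theta^i),v_0\eta_0\theta^m\rangle$ for $0\leq m\leq n+u-2$. Lemma \ref{skew} reads
$$e_i(j+l)=-e_j(i+l),\qquad 0\leq i,j\leq n-1,\quad 0\leq l\leq u-1.$$
If $u\geq2$, we apply this twice, for $i\leq n-2$ and $l\leq u-2$:
$$e_i(j+l+1)=-e_j(i+l+1)=e_{i+1}(j+l).$$
Thus $e_i(m)$ depends only on $i+m$. Then $T$ is symmetric in $v$ and $v'$, hence zero. We conclude that $u=1$.

Suppose now that the map is birational. Castelnuovo's bound gives $\gamma\leq n$ if $\varepsilon=0$, and $\gamma\leq n+2+(4-n)^+$ if $\varepsilon=1$. By (\ref{num}), we get $u\leq1+\varepsilon$ unless $n=3$ and $\gamma=6$. In that case $H$ is a smooth plane quintic, $\omega_H=N^2$ and $U=V$. The form $T$ is then alternating in its first two arguments and symmetric in its last two. Such a form is zero, so this case does not occur.

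\smallskip
{\em No surface is left.} By (\ref{eps}) and (\ref{num}), we now have
$$\omega_S\cdot H\leq3,\qquad\gamma\leq a+2,\qquad H^2\geq4,\qquad q\geq a\geq3.$$
The last inequality excludes Kodaira dimension $0$. Recall that $H$ is nef.

If $S$ is of general type, let $\omega_0$ be the pull-back of the canonical class of its minimal model. Debarre's inequality gives $\omega_0^2\geq6$. Hence $9\geq(\omega_0\cdot H)^2\geq\omega_0^2H^2\geq24$, which is absurd.

If $S$ has Kodaira dimension $1$, it has an elliptic fibration over a curve of genus $b\geq q-1\geq2$. Let $R$ be a fibre. The canonical bundle formula gives $\omega_S\cdot H\geq(2b-2)H\cdot R$, so $H\cdot R=1$. Then $\gamma=b$, and $H^2=2b-2-\omega_S\cdot H\leq0$, which is absurd.

So $S$ has a ruling $f:S\to C$ over a curve of genus $q$. If $H\to C$ has degree $\geq2$, it is ramified by Lemma \ref{index}. Hurwitz's formula then gives $\gamma\geq2q>a+2$. Hence $H$ is a section, which we identify with $C$. Applying $f_*$ to $0\to\OO_S\to\OO_S(H)\to N\to0$ gives an extension of $N$ by $\OO_C$, with a class $\xi\in H^1(N^{-1})$. Up to sign, $e$ is the coboundary map of this sequence. So $T(v,v',\eta)=\pm\langle\xi,vv'\eta\rangle$ is symmetric in $v$ and $v'$, hence zero. This last contradiction proves the lemma.
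\end{proof}

\subsection{The surface is ruled}

By Lemma \ref{nonspecial},
$$n\leq h^0(N)=H^2+1-\gamma\leq s+1-a=n.$$
So $H^2=s$ and $\gamma=a$. Since $a\leq q\leq\gamma$, we also have $q=a$. By adjunction, $\omega_S\cdot H=a-n-1<0$. As $H$ is nef, $S$ is ruled over a curve $C$ of genus $a$. The map $H\to C$ is non-constant between curves of the same positive genus, hence \'etale. By Lemma \ref{index}, $H$ is a section.

In a reducible fibre, $H$ meets a single component, and this component has multiplicity one. Such a fibre always contains a $(-1)$-curve other than a given component of multiplicity one. Contracting these curves in turn, we reach a $\P^1$-bundle without touching $H$. Theorem \ref{T3} is proved.\qed

\section{End of the proof}

\subsection{Proof of Theorem \ref{T1}}

Suppose $g\geq\pi(n,a,d)$. We have
$$\pi(n,a,d)\geq\sum_{j\geq1}(d-js)^+\geq\frac{d(d-s)}{2s}.$$
The right-hand side exceeds $d^2/(2s+2)+14(s+1)d$ as soon as $d>s(s+1)(28s+29)$. This holds because $d\geq30(s+1)^3$. As $s\geq3$, we also have $d\geq81(s+1)^2$.

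The first part of Theorem \ref{T3}, with $k=s+1$, shows that $F$ is cut out by a surface with $H^2\leq s$. By the second part, $X$ maps birationally onto a curve $Y$ in a $\P^1$-bundle over a curve $C$ of genus $a$. Moreover $Y\cdot H=d$, where $H$ is a section with $H^2=s$. The curve $Y$ is not a fibre, since $g>0$. Then (\ref{adj}) gives
$$g\leq p_a(Y)\leq\pi(n,a,d).$$
So equality holds throughout, and $Y$ is smooth. The variety $A$ lies in a translate of the image of $\Pic^0C$, and has the same dimension. Proposition \ref{sharp} shows that the bound is attained.\qed

\subsection{Proof of Corollary \ref{Cor}}

Suppose $g\geq41d^{3/2}$. By Lemma \ref{model}, $g<9d^2/2$, whence $d>81$. Put $k=\lceil d^2/g\rceil$. Either $k=1$, or $k\leq2d^2/g\leq2\sqrt d/41$. In both cases $k\leq\sqrt d/9$. Hence $d^2/(2k)\leq g/2$ and $14kd<g/2$. Theorem \ref{T3} gives a surface with $H^2\leq k-1<d^2/g$.

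Now let $n\geq3$ and $(n,a)\neq(3,2)$, so that no surface has $H^2<s$. If $d\geq81s^2$, Theorem \ref{T3} with $k=s$ gives
$$g\leq\frac{d^2}{2s}+14sd\leq\frac{d^2}{2s}+2d^{3/2}.$$
If $d<81s^2$, the inequality $g\geq41d^{3/2}$ would give a surface with $H^2<\sqrt d/41<s$. So $g<41d^{3/2}$.\qed

\subsection{Proof of Theorem \ref{T2}}

We use Faltings's theorem \cite{F}: {\em an irreducible subvariety of an abelian variety over a number field, whose rational points are Zariski dense, is a translate of an abelian subvariety.}

If a closed point $P$ of degree $d$ has $h^0(P)\geq2$, it is a fibre of a map of degree $d$ to $\P^1$. In both parts of the theorem $g>0$, so such a point has $d\geq2$ and is a pull-back. Hence the points of $\Sigma$ have $h^0=1$, and $\Sigma$ injects into $(\Pic^dX)(K)$.

Let $\Sigma'\subset\Sigma$, and let $A$ be a component of dimension $a\geq1$ of its closure. By Faltings's theorem, $A$ is an abelian translate. Its general class has $h^0=1$. So it defines an abelian family $F$ of type $(a,a,d)$, in which points of $\Sigma'$ are dense.

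A decomposition of the generic member over $K(F)$ would specialize to the rational points of a dense open set. As closed points do not decompose, (S1) holds. As the points of $\Sigma$ are not pull-backs, (S2) holds. Thus $F$ is simple, and it has rational points, so no extension of $K$ was needed in \S2.1.

Taking $\Sigma'=\Sigma$, we get the second part of the theorem from Corollary \ref{Cor} and Theorem \ref{T1}, with $n=a$.

For the first part, Corollary \ref{Cor} provides a surface over $K$, of irregularity $\geq a$, which accounts for the points of $\Sigma'$ in a dense open subset of $A$. Starting from $\Sigma'=\Sigma$, we remove these points and repeat the argument. The closure of the remaining set decreases strictly at each step. After finitely many steps it is finite.\qed

\end{document}
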